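\documentclass{amsart}

\usepackage{amssymb,amsthm}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ad}{Ad}

\title[Uniqueness of equivariant quantization]{Uniqueness of the Equivariant Quantization\\ of Teichm\"uller Spaces and Character Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The quantum Teichm\"uller space and the Kauffman bracket skein algebra deform algebras of functions on a character variety, and the mapping class group acts on both. We show that this symmetry alone determines them. For every simply connected simple group $G$ and every surface of genus at least $4$ (at least $3$ if it has punctures), all equivariant formal deformations of the regular or rational functions on the $G$-character variety are obtained from any one quantization by changing the parameter. In particular, the Chekhov-Fock coordinate changes are determined by their classical limit up to a unique gauge transformation, with no locality assumption.
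\end{abstract}

\maketitle

Let $S$ be a compact connected oriented surface of genus $g$ with $n\geq 0$ boundary components, which we also regard as punctures, and let $\Gamma$ be its mapping class group. For $n\geq 1$, Chekhov and Fock \cite{CF} and Kashaev \cite{Kas} quantized the Teichm\"uller space of $S$. In the version of Bonahon and Liu \cite{BL,Liu}, one attaches a skew field to each ideal triangulation and an isomorphism $\Phi_{\lambda\lambda'}$ to each change of triangulation. Bai \cite{Bai} proved that, when $\chi(S)<-2$, these isomorphisms are unique up to rescaling and inverting the generators, provided that they satisfy a Locality Condition. This condition asks that the formulas depend only on the region where $\lambda$ and $\lambda'$ differ, and it reduces the problem to an equation for one function of one variable.

The Locality Condition is tied to one construction. It has no meaning for closed surfaces, and it does not apply to the quantizations of character varieties that come from skein theory \cite{Tur,BFK}, quantum groups \cite{AGS,BBJ} or associators \cite{AMR,LS}. What all of these constructions aim to preserve is the action of $\Gamma$. We prove that this action suffices for uniqueness, in all ranks.

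More precisely, let $G$ be a simply connected simple complex algebraic group, and let $X=\Hom(\pi_1S,G)\git G$. We write $\cA$ for any one of the following commutative algebras:
\begin{itemize}
\item the ring $\C[X]$ of regular functions;
\item the field $\C(X)$ of rational functions;
\item when $n\geq1$, the field $\C(\cX)$ of rational functions on the space $\cX$ of framed local systems \cite{FG1} for the adjoint group of $G$.
\end{itemize}
For $G=\mathrm{SL}_2$, the last one is the field of rational functions in the shear coordinates of Teichm\"uller space. Each carries an action of $\Gamma$ and the Goldman bracket $\{\,,\}$ \cite{Gol}. The subalgebra $Z=\cA^\Gamma$ consists of functions of the boundary eigenvalues (Lemma~\ref{functions}), so $Z=\C$ when $S$ is closed.

A \emph{deformation} of $\cA$ is a unital associative $\C[[h]]$-algebra $A$, $h$-adically complete and without $h$-torsion, together with an action of $\Gamma$ by $\C[[h]]$-algebra automorphisms and an equivariant identification $A/hA=\cA$. Both the product and the action are allowed to deform, and no further condition is placed on either. Isomorphisms of deformations are required to be equivariant and to reduce to the identity modulo $h$.

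A \emph{quantization} is a deformation $\cQ=\cA[[h]]$, with unit $1$, such that the product and the action are power series in $h$ with $Z$-bilinear and $Z$-linear coefficients, and such that the commutator is a non-zero constant multiple of $h\{\,,\}$ modulo $h^2$. Substituting any $f\in hZ[[h]]$ for $h$ in these series gives a deformation $\cQ_f$.

We call $S$ \emph{large} if $g\geq 4$, or if $g=3$ and $n\geq 1$.

\begin{theorem}\label{main}
Assume that $S$ is large, and let $\cQ$ be a quantization of $\cA$. Then every deformation of $\cA$ is isomorphic to $\cQ_f$ for a unique $f\in hZ[[h]]$, and the isomorphism is unique.
\end{theorem}

For example, the skein algebra with Kauffman parameter $-e^h$ is a quantization of $\C[X]$ for $G=\mathrm{SL}_2$ \cite{Tur,BFK,PS}. It is therefore the universal equivariant deformation of the $\mathrm{SL}_2$-character variety. The cluster quantizations of Fock and Goncharov \cite{FG2} and of Goncharov and Shen \cite{GS} play the same role for $\C(\cX)$. When $S$ is closed, every deformation whose commutator is non-zero modulo $h^2$ is a quantization (Lemma~\ref{bivectors}). Any two such deformations, however they were constructed, are thus equivariantly isomorphic after an invertible change of $h$.

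We now return to Bai's setting. An ideal triangulation $\lambda$ has shear coordinates $Y_i$ and an antisymmetric integer matrix $(\sigma_{ij})$. Let $\cD_\lambda$ be the space of power series in $h$ over the field of rational functions in the $Y_i$, with the Moyal product
$$
p*p'=\mathrm{mult}\circ\exp\Bigl(h\sum\sigma_{ij}\,Y_i\partial_{Y_i}\otimes Y_j\partial_{Y_j}\Bigr)(p\otimes p').
$$
Then $Y_i*Y_j=q^{2\sigma_{ij}}Y_j*Y_i$ for $q=e^h$. This is the completion of the Chekhov-Fock algebra at $q=1$, and the $\Phi_{\lambda\lambda'}$ extend to it. A mapping class $\varphi$ induces an isomorphism $\varphi_*:\cD_\lambda\to\cD_{\varphi\lambda}$ by relabelling edges.

\begin{theorem}\label{teich}
Assume that $S$ is large and $n\geq1$. Let $\Psi_{\lambda\lambda'}:\cD_{\lambda'}\to\cD_\lambda$ be $\C[[h]]$-algebra isomorphisms such that
\begin{enumerate}
\item $\Psi_{\lambda\lambda''}=\Psi_{\lambda\lambda'}\circ\Psi_{\lambda'\lambda''}$;
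\item $\Psi_{\varphi\lambda,\varphi\lambda'}\circ\varphi_*=\varphi_*\circ\Psi_{\lambda\lambda'}$ for all $\varphi\in\Gamma$;
\item $\Psi_{\lambda\lambda'}$ reduces modulo $h$ to the change of shear coordinates.
\end{enumerate}
Then there is a unique family of automorphisms $\Theta_\lambda$ of $\cD_\lambda$, equal to the identity modulo $h$, such that $\Theta_{\varphi\lambda}\circ\varphi_*=\varphi_*\circ\Theta_\lambda$ and
$\Psi_{\lambda\lambda'}=\Theta_\lambda\circ\Phi_{\lambda\lambda'}\circ\Theta_{\lambda'}^{-1}$.
\end{theorem}

Apart from \cite{Bai}, the closest earlier work is that of Andersen \cite{And}, who showed that the uniqueness of invariant star products within a given equivalence class, on compact moduli spaces, would follow from a vanishing of first cohomology. With this motivation, Andersen and Villemoes \cite{AV} proved that $H^1(\Gamma,\C[X])=0$ for $G=\mathrm{SL}_2$, using the basis of multicurves. Particular constructions have been compared with one another, for instance in \cite{KKMP,Pul}. To our knowledge, no classification of all equivariant deformations was known, even for $\mathrm{SL}_2$.

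The main step is to show that $H^1(\Gamma,\Der\C(X))=0$. This says that the birational action of $\Gamma$ on $X$ is infinitesimally rigid. There are two ingredients. The first is that, in a deformed action, each Dehn twist can be put back in its standard form. The second is that a deformed action determines a deformation of the group law of $G$ itself, whose associativity comes from a chain of three curves. Since $G$ is semisimple, this deformation is trivial. We also use the passage from Dehn twists to twist flows, familiar from the ergodicity theorems of Goldman, Pickrell and Xia \cite{PX,GX}.

Our results are formal in $h$, whereas Bai's theorem holds over $\C(q)$ and also in low genus. Some restriction on the genus is natural here, since in genus two Arthamonov and Shakirov \cite{AS,Art} found a second deformation parameter compatible with $\Gamma$. We leave the closed surface of genus three open.

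\section{Character varieties and simple closed curves}
\label{sect:curves}

From now on $S$ is large. Let $T\subset G$ be a maximal torus, of dimension $r$, and let $\ft\subset\fg$ be the Lie algebras. Put $R(F)=\Hom(\pi_1F,G)$, $R=R(S)$ and $B=(G\git G)^n$. The boundary holonomies define a map $R\to B$. We use three published facts.
\begin{enumerate}
\item[(a)] The variety $R$ is irreducible and normal, hence so is $X$. This is clear for $n\geq1$; for $n=0$ see \cite{Li,HSS}.
\item[(b)] For $k\geq2$, the product of $k$ commutators $G^{2k}\to G$ is flat (\cite{Li}; see also the introduction of \cite{LL}).
\item[(c)] For any field $\Bbbk\supset\C$, every non-central element of $G(\Bbbk)$ is a commutator in $G(\Bbbk)$ \cite{EG}.
\end{enumerate}

Curves are simple and closed. Subsurfaces are compact, connected and $\pi_1$-injective, and a \emph{handle} is a one-holed torus. A subsurface is \emph{non-abelian} if its fundamental group is. Standard facts about mapping class groups can be found in \cite{FM}.

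For $\rho\in R$ and $F\subset S$, we write $H^i(F)$ and $H_i(F)$ for (co)homology with coefficients in $\fg$ twisted by $\Ad\circ\rho$. The Killing form makes them dual to each other. Unless stated otherwise $\rho$ is \emph{very general}, that is, it avoids a countable union of proper subvarieties. Then every non-trivial loop has regular semisimple holonomy, and $H^0(F)=0$ for every non-abelian $F$. Indeed, each of these conditions is open, and holds for a Fuchsian representation composed with the principal homomorphism $\mathrm{SL}_2\to G$. The tangent space of $X$ at $\rho$ is $H^1(S)$, and that of $R$ is the space of cocycles.

Let $F$ be a disjoint union of subsurfaces in the interior of $S$, and let $F^c$ be the closure of its complement. Poincar\'e-Lefschetz duality gives an exact sequence
\begin{equation}\label{dual}
H_1(F^c)\to H^1(S)\to H^1(F)\oplus H^1(\partial S)\to H_0(F^c).
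\end{equation}
If $F$ is connected and contains the base point, we may replace $H^1(S)$ and $H^1(F)$ by the spaces of cocycles. Thus $R\to R(F)\times B$ is dominant when all components of $F^c$ are non-abelian. We call a subsurface $F$ \emph{admissible} if $H^1(S)\to H^1(F)$ is onto, in which case $R\to R(F)$ is dominant. By duality again, this holds if every component of $F^c$ is non-abelian or meets $\partial S$. In particular, handles and two-holed tori are admissible.

For a curve $\alpha$, the spaces $H^0(\alpha)$, $H^1(\alpha)$ and $H_1(\alpha)$ are identified with the Cartan subalgebra $\ft_\alpha$ that centralizes the holonomy. Let $\ell_\alpha:H^1(S)\to\ft_\alpha$ be the restriction map. Goldman's bivector is the map $\Pi:H_1(S)=H^1(S,\partial S)\to H^1(S)$, and $\xi_\alpha=\Pi\ell_\alpha^*:\ft_\alpha\to H^1(S)$ is infinitesimal bending along $\alpha$ \cite{Gol}. Its image $L_\alpha$ is the kernel of restriction to $S-\alpha$. The Mayer-Vietoris sequence gives the following.
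\begin{equation}\label{indep}
\parbox{0.85\textwidth}{If disjoint curves $\alpha_i$ cut $F$ into non-abelian pieces, then the $\xi_{\alpha_i}$ induce an injection $\bigoplus\ft_{\alpha_i}\to H^1(F)$.}
\end{equation}

A \emph{chain} is a sequence of curves in which consecutive curves meet once and the others are disjoint. A regular neighbourhood of a chain of length $m$ is a double cover of a disc branched at $m+1$ points. Choose a base point on its boundary and lift Artin's action of the braid group. This gives a free basis $x_1,\dots,x_m$ of its fundamental group, representing the curves of the chain, on which the Dehn twists $t_i$ along these curves act by
\begin{equation}\label{chain}
t_i(x_{i-1})=x_{i-1}x_i^{-1},\qquad t_i(x_{i+1})=x_ix_{i+1},\qquad t_i(x_j)=x_j\ \text{ otherwise}.
\end{equation}
We use the same letter for a loop $x_i$ and for its curve.

The next lemma is an algebraic form of the infinitesimal transitivity established by Pickrell and Xia \cite{PX} for compact groups. We give a direct proof.

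\begin{lemma}\label{span}
Let $F$ be a subsurface of positive genus. A class in $H^1(F)$ that vanishes on every non-separating curve of $F$ is zero. Equivalently, the groups $H_1(\alpha)$ of these curves span $H_1(F)$.
\end{lemma}

\begin{proof}
First let $F$ be a handle. Put $a=\rho(x_1)$ and $b=\rho(x_2)$, and conjugate so that $b\in T$. Represent the class by a cocycle $v$ with $v(x_2)=0$, and let $\eta=v(x_1)$. Then $v(x_1x_2^j)=\eta$, so $\eta$ is orthogonal to the centralizer $\fg^{ab^j}$ for every $j$. The powers of $b$ are Zariski dense in $T$. Hence $\eta$ is orthogonal to $\fg^{as}$ for all $s\in T$ such that $as$ is regular.

The elements of the $r$-dimensional space $(1-\Ad a)\ft$ have the same property, and $v$ is a coboundary if $\eta$ is one of them. So it suffices to show that these centralizers span a subspace of codimension at most $r$. This is an open condition on $a$. Take $a=\exp\varepsilon x$ and $s=\exp\varepsilon\tau$, and let $\varepsilon\to0$. It then suffices to find $x\in\fg$ such that all the elements $x+\tau$ with $\tau\in\ft$ are regular, and such that their centralizers span a subspace of codimension at most $r$.

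Let $x$ be the sum of root vectors for all positive roots and for the negatives of the simple roots. Every $x+\tau$ is regular \cite{Kos}. Suppose that $\eta$ is orthogonal to all the centralizers, so that $\eta\in[x+\tau,\fg]$ for all $\tau$. As $\operatorname{ad}(x+\tau)$ has constant rank, there is a polynomial map $\zeta:\ft\to\fg$ with $[x+\tau,\zeta(\tau)]=\eta$. Choose it of minimal degree $d$, with homogeneous parts $\zeta_j$. Then $[\tau,\zeta_d]=0$, so $\zeta_d$ takes values in $\ft$.

Suppose that $d\geq1$. Then $[x,\zeta_d]+[\tau,\zeta_{d-1}]=0$, which shows that $\mu(\tau)$ divides $\mu(\zeta_d(\tau))$ for every positive root $\mu$. It follows that $\zeta_d=\sum p_i\nabla I_i$, where $I_1,\dots,I_r$ are the basic invariant polynomials on $\fg$ and the $p_i$ are homogeneous polynomials on $\ft$. (This is Saito's criterion \cite{Sai}: in Cramer's rule, the denominator is the product of the positive roots, and the numerators vanish on every root hyperplane.) Since $\nabla I_i(x+\tau)$ commutes with $x+\tau$, we can subtract $\sum p_i(\tau)\nabla I_i(x+\tau)$ from $\zeta$ and lower its degree, a contradiction. Hence $\zeta$ is constant and $\eta\in[x,\ft]$, a space of dimension at most $r$.

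Next let $F$ be a two-holed torus, with basis $x_1,x_2,x_3$. The class vanishes on every handle, so we may assume that $v(x_1)=v(x_2)=0$. The handles with bases $(x_2,x_3)$ and $t_1(x_2,x_3)=(x_1x_2,x_3)$ show that
$$v(x_3)=(1-\Ad\rho(x_3))z=(1-\Ad\rho(x_3))z',$$
where $z$ centralizes $\rho(x_2)$ and $z'$ centralizes $\rho(x_1x_2)$. So $z-z'$ centralizes $\rho(x_3)$. The centralizers of three general elements of $G$ are linearly independent, as one sees from a regular element of $T$ and two opposite regular unipotent elements. Therefore $z=0$ and $v=0$.

In general, choose a handle $C\subset F$. The group $\pi_1F$ is generated by $\pi_1C$ and the fundamental groups of finitely many two-holed tori $U_j\supset C$. The class vanishes on each $U_j$, and hence on $F$ because $H^0(C)=0$.
\end{proof}

When $F=S$ we can choose the $U_j$ to have connected complement, and the proof uses only that $\rho$ is very general on each $U_j$.

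\section{Dehn twists}
\label{sect:twists}

Let $K=\C(X)$, and let $M=\Der K$ be the space of rational vector fields on $X$. We view its elements as conjugation-equivariant rational sections of $\rho\mapsto H^1(S)$, and we view $L_\alpha$ as a subspace of $M$. For a subsurface or curve $F$, let $M^F\subset M$ be the kernel of restriction to $F$, and put $M_F=M/M^F$.

Let $\delta$ consist of $k\leq2$ disjoint, non-isotopic, non-separating curves $\alpha_i$. Consider the finite cover of $X$ on which the holonomy of each $\alpha_i$ is conjugated to an element $a_i\in T$. Let $X_\delta$ be an irreducible component of this cover, and let $K_\delta$ be its function field, a Galois extension of $K$. Bending defines a birational action of $T^k$ on $X_\delta$ with finite kernel. It preserves the map $(a_i):X_\delta\to T^k$, which is dominant by \eqref{dual}. The twist $t_{\alpha_i}$ acts on a point $p$ by bending it along $\alpha_i$ by $a_i(p)$. Twists along disjoint curves also lift to $X_\delta$, and they commute with the bending.

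Let $\sigma=\prod t_{\alpha_i}^{m_i}\neq1$. Let $\mathbb T$ be the product of those factors of $T^k$ for which $m_i\neq0$, and put $K_0=K_\delta^{\mathbb T}$. As for any torus action, $K_\delta$ is the fraction field of the Laurent polynomial ring
$$P=\bigoplus_\chi K_0\,y^\chi$$
spanned by the semi-invariants. Here $\chi$ runs over a finite index sublattice of the characters of $\mathbb T$. The automorphism $\sigma$ multiplies $K_0y^\chi$ by $\chi\bigl((a_i^{m_i})_i\bigr)\in K_0$, and these scalars are pairwise distinct. A $\sigma$-stable ideal is therefore graded, so that
\begin{equation}\label{simple}
\text{the only $\sigma$-stable ideals of $P$ are $0$ and $P$.}
\end{equation}

Let $V$ be obtained by extending scalars from $K$ to $K_\delta$ in one of $K$, $M$, $\Lambda^2M$, or $M_F$ with $F\supset\delta$. Then $V=V_0\otimes_{K_0}K_\delta$, where $V_0$ is the space of $\mathbb T$-invariants. Differentiating the formula for the twist shows that, for $m_i\neq0$, the twist $t_{\alpha_i}$ acts on $\mathbb T$-invariant vector fields by $1+N_{\alpha_i}$, where
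$$N_\alpha=\pm\,\xi_\alpha\ell_\alpha.$$
The sign depends only on conventions. We have $N_{\alpha_i}N_{\alpha_j}=0$, so $\sigma$ is unipotent on $V_0$. Consequently, $\sigma-1$ is invertible on $V_0y^\chi$ for every $\chi\neq0$.

\begin{lemma}\label{normal}
If $v\in V$ and $(\sigma-1)^jv=0$ for some $j$, then $v\in V_0$.
\end{lemma}

\begin{proof}
The elements $\sigma^iv$ span a finite dimensional $K_0$-space. Their common denominators form a non-zero $\sigma$-stable ideal of $P$, so $v\in V_0\otimes P$ by \eqref{simple}. The components of $v$ with $\chi\neq0$ vanish because $\sigma-1$ is invertible on them.
\end{proof}

\section{Invariant functions and tensors}
\label{sect:invariants}

\begin{lemma}\label{fields}
Let $F$ be a subsurface of positive genus, and let $v\in M_F$. If $v$ is fixed by the twist along a non-separating curve $\alpha$ of $F$, then $\ell_\alpha v=0$. If it is fixed by all such twists, then $v=0$. In particular $M^\Gamma=0$.
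\end{lemma}

\begin{proof}
Lemma~\ref{normal} gives $N_\alpha v=0$ in $M_F$, so $\ell_\alpha v=0$ by \eqref{indep}. Now apply Lemma~\ref{span}.
\end{proof}

\begin{lemma}\label{functions}
Let $F$ be a subsurface of genus two with one boundary component, containing the base point. A rational function on $R$ that is fixed by all twists in $F^c$ belongs to $\C(R(F)\times B)$. Similarly $K^\Gamma=\C(B)$, and this field is algebraically closed in $K$.
\end{lemma}

\begin{proof}
Let $\beta$ be a non-separating curve of $F^c$. The orbit of a very general $\rho$ under $t_\beta$ is Zariski dense in its orbit under bending along $\beta$. So the differential of the function vanishes on these bending directions. By Lemma~\ref{span} and \eqref{dual}, they span the kernel of the differential of $R\to R(F)\times B$. Hence the function is algebraic over $\C(R(F)\times B)$.

It remains to see that this field is algebraically closed in $\C(R)$. Remove a handle of $F^c$ from $S$ to get a surface $S'$. The free group $\pi_1S'$ has a basis containing a basis of $\pi_1F$ and loops around the $n$ components of $\partial S$. The general fibre of $G\to G\git G$ is irreducible, so $\C(R(F)\times B)$ is algebraically closed in $\C(R(S'))$. The generic fibre of $R\to R(S')$ is obtained by extension of scalars from the generic fibre of the commutator map. The latter is smooth and irreducible, and it has a rational point by (c), so it is geometrically irreducible. This proves the first statement. The second follows from the same argument with $F$ empty.
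\end{proof}

\begin{lemma}\label{bivectors}
Every $\Gamma$-invariant element of $\Lambda^2M$ belongs to $\C(B)\,\Pi$.
\end{lemma}

\begin{proof}
View the bivector as a skew map $\Pi':H_1(S)\to H^1(S)$, and let $\alpha$ be non-separating. Lemma~\ref{normal} gives $N_\alpha\Pi'+\Pi'N_\alpha^*=0$. Since $\xi_\alpha$ is injective, it follows that $\Pi'\ell_\alpha^*=\xi_\alpha J_\alpha$ for a unique endomorphism $J_\alpha$ of $\ft_\alpha$. The entries of $J_\alpha$ lie in $K_\alpha$ and are fixed by the twists in $S-\alpha$. By Lemmas~\ref{normal} and~\ref{span} and by \eqref{dual}, they are algebraic functions of the eigenvalues along $\alpha$ and of the point of $B$.

Let $\beta$ meet $\alpha$ once, at the base point. Then $\langle\ell_\beta\xi_\alpha z,z'\rangle=\pm\langle z,z'\rangle$ for $z\in\ft_\alpha$ and $z'\in\ft_\beta$ \cite{Gol}. So the skew-symmetry of $\Pi'$ gives $\langle J_\alpha z,z'\rangle=\langle z,J_\beta z'\rangle$. By \eqref{dual}, we can deform $\rho$ so as to conjugate $\rho(\beta)$ by any $u\in G$ near $1$, while $\rho(\alpha)$ and the point of $B$ stay fixed. Hence
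$$\langle J_\alpha z,\Ad_uz'\rangle=\langle z,\Ad_uJ_\beta z'\rangle.$$
As $\fg$ is simple, the operators $\Ad_u$ span $\operatorname{End}\fg$. Therefore $J_\alpha$ and $J_\beta$ are the same scalar. Any two non-separating curves are joined by a sequence of curves in which consecutive ones meet once, so this scalar $p$ does not depend on $\alpha$. Lemma~\ref{span} gives $\Pi'=p\,\Pi$, and $p\in K^\Gamma=\C(B)$.
\end{proof}

The remaining ingredient of Theorem~\ref{main} is the following rigidity statement.

\begin{proposition}[Main step]\label{step}
If $S$ is large, then $H^1(\Gamma,M)=0$.
\end{proposition}

\section{Proof of Proposition \ref{step}}
\label{sect:step}

Let $E$ be an affine space over $M$, with an affine action of $\Gamma$ whose linear part is the natural action. We must find a fixed point. We begin with a single twist.

\begin{lemma}\label{fixed}
For every non-separating curve $\alpha$, the twist $\sigma=t_\alpha$ has a fixed point in $E$.
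\end{lemma}

\begin{proof}
We use the notation of Section~\ref{sect:twists} with $\delta=\alpha$ and $V=M\otimes K_\alpha$, and we enlarge $E$ to an affine space over $V$. By averaging over the Galois group, it suffices to find a fixed point there. Choose a point $e$ and put $u(\varphi)=\varphi e-e$. For every non-separating curve $\beta$ of $S-\alpha$,
\begin{equation}\label{comm}
(t_\beta-1)u(\sigma)=(\sigma-1)u(t_\beta).
\end{equation}

We first remove the poles of $u(\sigma)$. Let
$$W=\bigoplus_\fp V/(V_0\otimes P_\fp)$$
be the module of polar parts, where $\fp$ runs over the height one primes of $P$. The kernel of $V\to W$ is $V_0\otimes P$. The quotient $W/(\sigma-1)W$ is a direct sum indexed by the $\sigma$-orbits of primes, and the image of $u(\sigma)$ in it is fixed by every $t_\beta$ because of \eqref{comm}.

Suppose that this image is not zero. Its support is then a non-empty finite set of orbits, permuted by each $t_\beta$. Let $\fp=(Q)$ belong to one of them. For each $\beta$, some element $t_\beta^m\sigma^l$ with $m\neq0$ preserves $\fp$. This element preserves each $K_0y^\chi$, so it multiplies $Q$ by an element of $K_0$. It therefore fixes the ratio $p$ of two chosen non-zero terms of $Q$. By Lemma~\ref{normal} for $\alpha\cup\beta$, the differential $dp$ vanishes on $L_\beta$. This holds for every $\beta$, and Lemma~\ref{span} for $S-\alpha$ shows that $L_\alpha\subset\sum L_\beta$. So $dp$ vanishes on $L_\alpha$. This is impossible, since $p$ is a semi-invariant of non-zero weight.

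The polar part of $u(\sigma)$ is thus $(\sigma-1)w$ for some $w\in W$. The image of $w$ in the cokernel of $V\to W$ is a $\sigma$-invariant torsion element. Its annihilator is all of $P$ by \eqref{simple}, so $w$ comes from $V$. After changing $e$, we have $u(\sigma)\in V_0\otimes P$. A second change removes the components with $\chi\neq0$, so that $u(\sigma)\in V_0$. Averaging over the Galois group, we may also assume that $e\in E$.

Now \eqref{comm} gives $(\sigma-1)u(t_\beta)\in V_0$. By Lemma~\ref{normal} we get $u(t_\beta)\in V_0$, and therefore
$$(t_\beta-1)u(\sigma)=N_\alpha u(t_\beta)\in L_\alpha.$$
The image of $u(\sigma)$ in $M/L_\alpha=M_{S-\alpha}$ is thus fixed by every $t_\beta$, and it vanishes by Lemma~\ref{fields}. Hence $u(\sigma)\in L_\alpha\cap V_0\subset N_\alpha V_0=(\sigma-1)V_0$, which gives a fixed point.
\end{proof}

Choose a fixed point $e_\alpha\in E$ for each such twist. By Lemma~\ref{fields}, it is well defined modulo $M^\alpha$. We say that $e\in E$ is \emph{adapted} to a subsurface $F$ of positive genus if $e-e_\alpha\in M^\alpha$ for every non-separating curve $\alpha$ of $F$. This depends only on $e$ modulo $M^F$.

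\begin{lemma}\label{adapted}
\begin{enumerate}
\item Two points adapted to $F$ agree modulo $M^F$.
\item If $e$ is adapted to $F$, every mapping class preserving $F$ fixes $e$ modulo $M^F$.
\item If all twists along non-separating curves of $F$ fix $e$ modulo $M^F$, then $e$ is adapted to $F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Lemma~\ref{span}. Since $\varphi e_\alpha$ is fixed by $t_{\varphi\alpha}$, the point $\varphi e$ is adapted to $\varphi F$ whenever $e$ is adapted to $F$, and (2) follows. For (3), apply Lemma~\ref{fields} to $e-e_\alpha$.
\end{proof}

Our goal is now a point adapted to $S$. The next lemma will let us work with chains alone.

\begin{lemma}\label{boundary}
Let $x_1,x_2,x_3$ be a chain in $F$, and suppose that the boundary curves $\beta,\beta'$ of its neighbourhood are non-separating in $F$. If $t_1,t_2,t_3$ fix $e$ modulo $M^F$, then so do $t_\beta$ and $t_{\beta'}$.
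\end{lemma}

\begin{proof}
We work modulo $M^F$. Since $g\geq3$, the curves $\beta$ and $\beta'$ are not isotopic and cut $F$ into non-abelian pieces. By the chain relation, $\sigma=t_\beta t_{\beta'}=(t_1t_2t_3)^4$ fixes $e$. So $\sigma$ fixes $u=t_\beta e-e$. By Lemma~\ref{normal}, the field $u$ is invariant under both bendings, and hence $(t_\beta-1)^2u=0$. But $u=(t_\beta-1)(e-e_\beta)$. Lemma~\ref{normal} for $t_\beta$ now gives $u=N_\beta(e-e_\beta)\in L_\beta$. Likewise $u'=t_{\beta'}e-e\in L_{\beta'}$. Finally $0=\sigma e-e=u+t_\beta u'$ with $t_\beta u'\in L_{\beta'}$, so $u=u'=0$ by \eqref{indep}.
\end{proof}

We also need the rigidity of the group law of $G$, in birational form. We write $uz$ for $\Ad_uz$.

\begin{lemma}\label{weil}
Let $\Bbbk\supset\C$ be a field. Let $c:G\times G\dashrightarrow\fg$ be a rational map over $\Bbbk$ such that
\begin{equation}\label{cocycle}
u_1c(u_2,u_3)-c(u_1u_2,u_3)+c(u_1,u_2u_3)-c(u_1,u_2)=0.
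\end{equation}
Then $c(u_1,u_2)=s(u_1)+u_1s(u_2)-s(u_1u_2)$ for a rational map $s:G\dashrightarrow\fg$ over $\Bbbk$. This map is unique up to adding $z-uz$ with $z\in\fg\otimes\Bbbk$.
\end{lemma}

\begin{proof}
By \eqref{cocycle}, the formula
$$(z_1,u_1)(z_2,u_2)=\bigl(z_1+u_1z_2+c(u_1,u_2),\,u_1u_2\bigr)$$
defines a birational group law on $\fg\times G$. Weil's theorem \cite[Ch.~5]{BLR} provides an algebraic group $\widetilde G$ over $\Bbbk$ and a birational map $j:\fg\times G\dashrightarrow\widetilde G$ respecting the laws. The translations of the factor $\fg$ commute with right multiplications, so they become left multiplications by a subgroup $\fg\subset\widetilde G$. The second projection becomes a surjective homomorphism $\widetilde G\to G$ with kernel $\fg$. Being a birational map of $\fg$-torsors, $j$ is an isomorphism over a dense open subset of $G$.

By the Levi decomposition, $\widetilde G\to G$ has a section which is a homomorphism. Writing it as $u\mapsto j(-s(u),u)$ gives the required $s$. Two solutions differ by a rational crossed homomorphism $G\dashrightarrow\fg$. This is regular, and it is principal because $G$ is reductive.
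\end{proof}

The following lemma is the heart of the proof. We use a handle as a frame of reference to assign a deformed holonomy to certain loops, and then correct these holonomies so that they become multiplicative.

\begin{lemma}\label{genus2}
Every subsurface $\Sigma$ of genus two with one boundary component has an adapted point.
\end{lemma}

\begin{proof}
Regard $\Sigma$ as a neighbourhood of a chain $x_1,\dots,x_4$. Choose a handle $C$ in its complement, and join it to $\Sigma$ by a band at the base point. For $k\leq3$ we get a subsurface $C_k$ with fundamental group $\pi_1C*\langle x_1,\dots,x_k\rangle$. Here $C_1$ is a two-holed torus, and $C_2$ has genus two and one boundary component. The complement of $C_3$ is connected, with Euler characteristic $6-2g-n$, which is negative because $S$ is large. So by \eqref{dual},
\begin{equation}\label{generic}
\rho(x_1),\rho(x_2),\rho(x_3)\text{ are independent generic points of $G$ over }\Bbbk,
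\end{equation}
where $\Bbbk=\C(R(C)\times B)$. Let $\Gamma_C$ be the mapping class group of $S-C$. It acts on $\pi_1S$, fixing $\pi_1C$. It acts on $\C(R)$ by $(\varphi p)(\rho)=p(\rho\circ\varphi)$, fixing $\Bbbk$.

\medskip\noindent
Step 1: deformed holonomies.

By Lemma~\ref{span}, there are non-separating curves $\alpha_j$ in $C_1$, and class functions $p_j$ of their holonomies, such that the $dp_j$ form a basis of $H_1(C_1)\subset H_1(S)$. We choose them so that those with $\alpha_j\subset C$ include a basis of $H_1(C)$. Take $e_0\in E$ such that $(e_0-e_{\alpha_j})(p_j)=0$ for all $j$. A mapping class that fixes the oriented curve $\alpha_j$ preserves the $j$-th condition. Hence, for $\varphi\in\Gamma_C$,
\begin{equation}\label{e0}
\varphi e_0-e_0\in M^C,\qquad\text{and}\qquad\varphi e_0-e_0\in M^{C_1}\ \text{ if }\varphi(x_1)=x_1.
\end{equation}
In particular $E'=e_0+M^C$ is stable under $\Gamma_C$.

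Since $H^0(C)=0$, each $v\in M^C$ is represented by a unique cocycle vanishing on $\pi_1C$. We write $v(\gamma):R\dashrightarrow\fg$ for its value on a loop $\gamma$. For $e\in E'$ and $\gamma=\varphi(x_1)$ with $\varphi\in\Gamma_C$, define
$$\langle e,\gamma\rangle=(e-\varphi e_0)(\gamma).$$
This does not depend on the choice of $\varphi$, by \eqref{e0}. It satisfies
\begin{equation}\label{pairing}
\langle e+v,\gamma\rangle=\langle e,\gamma\rangle+v(\gamma),\qquad\langle\varphi e,\varphi\gamma\rangle=\varphi\langle e,\gamma\rangle
\end{equation}
for all $v\in M^C$ and $\varphi\in\Gamma_C$.

\medskip\noindent
Step 2: the deformed group law.

Call a pair of loops \emph{standard} if it is in the $\Gamma_C$-orbit of $(x_1,x_2)$. By \eqref{chain} we have $t_2t_1(x_2)=x_1$ and $t_1(x_2)=x_1x_2$. So if $(\gamma,\gamma')$ is standard, then $\gamma$, $\gamma'$ and $\gamma\gamma'$ all lie in the orbit of $x_1$. Also $t_{i+1}t_it_{i-1}$ sends $(x_i,x_{i+1})$ to $(x_{i-1},x_i)$. Hence the pairs $(x_i,x_{i+1})$ are standard, and so are
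$$
(x_1x_2,x_3)=t_1(x_2,x_3),\qquad(x_1,x_2x_3)=t_3^{-1}(x_1,x_2),
$$
$$
(x_{i-1}x_i^{-1},x_i)=t_i(x_{i-1},x_i).
$$

For a standard pair, put
$$c_{\gamma,\gamma'}=\langle e,\gamma\rangle+\rho(\gamma)\langle e,\gamma'\rangle-\langle e,\gamma\gamma'\rangle.$$
By \eqref{pairing}, this is independent of $e\in E'$, and $\varphi c_{\gamma,\gamma'}=c_{\varphi\gamma,\varphi\gamma'}$. In particular $c_{x_1,x_2}$ is fixed by the twists in the complement of $C_2$. By Lemma~\ref{functions}, it equals $c(\rho(x_1),\rho(x_2))$ for a rational map $c:G\times G\dashrightarrow\fg$ over $\Bbbk$. Applying $\Gamma_C$, we get $c_{\gamma,\gamma'}=c(\rho(\gamma),\rho(\gamma'))$ for every standard pair, with the same $c$.

Directly from the definition,
$$\rho(x_1)c_{x_2,x_3}-c_{x_1x_2,x_3}+c_{x_1,x_2x_3}-c_{x_1,x_2}=0.$$
By \eqref{generic}, the map $c$ therefore satisfies \eqref{cocycle}. Let $s$ be given by Lemma~\ref{weil}, and put $\langle e,\gamma\rangle'=\langle e,\gamma\rangle-s(\rho(\gamma))$. This corrected pairing still satisfies \eqref{pairing}, and for standard pairs
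\begin{equation}\label{mult}
\langle e,\gamma\gamma'\rangle'=\langle e,\gamma\rangle'+\rho(\gamma)\langle e,\gamma'\rangle'.
\end{equation}

\medskip\noindent
Step 3: the adapted point.

For $e\in E'$, let $v_e$ be the cocycle on the free group $\pi_1\Sigma$ with $v_e(x_i)=\langle e,x_i\rangle'$. Another choice of $s$ changes $v_e$ by a coboundary. Since $c$ is equivariant under conjugation by $G$, the class $[v_e]\in H^1(\Sigma)$ is equivariant as well. As $\Sigma$ is admissible, this class is an element of $M_\Sigma$.

By \eqref{chain} and \eqref{mult}, we have $v_e(t_ix_j)=\langle e,t_ix_j\rangle'$ for all $i$ and $j$. Together with \eqref{pairing}, this gives
$$t_i[v_e]=[v_{t_ie}],\qquad[v_{e+v}]=[v_e]+v|_\Sigma\quad(v\in M^C).$$
Thus the point $e-[v_e]$ of $E/M^\Sigma$ is independent of $e\in E'$, and is fixed by $t_1,\dots,t_4$. By Lemma~\ref{boundary}, it is also fixed by the twists along the boundary of a neighbourhood of $x_1\cup x_2\cup x_3$. These twists include Humphries' generators of the mapping class group of $\Sigma$. We conclude by Lemma~\ref{adapted}(3).
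\end{proof}

It remains to enlarge the subsurface. Suppose that $F=F_1\cup F_2$, where $F_1\cap F_2$ is connected and non-abelian. The Mayer-Vietoris sequence shows that $M^F=M^{F_1}\cap M^{F_2}$, and that $M^{F_1\cap F_2}=M^{F_1}+M^{F_2}$ if $F$ is admissible. With Lemma~\ref{adapted}, this gives two gluing rules for such a decomposition.
\begin{enumerate}
\item[(G1)] If $F$ is admissible, $F_1\cap F_2$ has positive genus, and each $F_i$ has an adapted point, then some point is adapted to both $F_1$ and $F_2$.
\item[(G2)] If $e$ is adapted to both, and a curve $\beta\subset F$ is contained in or disjoint from each $F_i$, then $t_\beta$ fixes $e$ modulo $M^F$.
\end{enumerate}

\begin{lemma}\label{induction}
Every admissible subsurface $F$ of genus at least two with non-empty boundary has an adapted point.
\end{lemma}

\begin{proof}
We use induction on $-\chi(F)$, starting from Lemma~\ref{genus2}. Let $F$ have genus $g'$ and $b$ boundary components, with $(g',b)\neq(2,1)$. Then $F$ is a plumbing of annuli around curves
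$$x_1^1,\dots,x_1^k,\ x_2,\dots,x_m,$$
where the $x_1^j$ are pairwise disjoint and each sequence $x_1^j,x_2,\dots,x_m$ is a chain. We take $(k,m)=(b,2g')$ if $g'\geq3$, and $(k,m)=(b-1,5)$ if $g'=2$. In both cases $m\geq5$. Let $F[i,i']$ be the union of the annuli around the curves with lower index between $i$ and $i'$.

The subsurface $F[1,m-1]$ is admissible and has genus at least two, so it has an adapted point by induction. The subsurface $F[m-3,m]$ has one by Lemma~\ref{genus2}. They meet in a two-holed torus, so by (G1) some point $e$ is adapted to both. Now apply (G2) to the following decompositions of $F$:
\begin{itemize}
\item $F[1,m-1]\cup F[m-3,m]$, for the curves $x_{m-3}$, $x_{m-2}$ and $x_{m-1}$;
\item $F[1,m-2]\cup F[m-3,m]$, for the curve $x_m$;
\item $F[1,m-1]\cup F[m-2,m]$, for all the other curves.
\end{itemize}
We find that the stabilizer $H$ of $e$ modulo $M^F$ contains the twists along all our curves. By Lemma~\ref{boundary}, it also contains the twists along the boundary curves of the chains $x_1^j,x_2,x_3$. By Lemma~\ref{adapted}(3), it suffices to show that $H$ is transitive on the non-separating curves of $F$.

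If $m$ is even, these twists and the boundary twists generate the mapping class group of $F$ \cite[Prop.~2.10]{LP}, and we are done.

If $m=5$, the same argument shows that $H$ contains all non-separating twists of $F'=F[1,4]$, and hence its whole mapping class group. The surface $F$ is obtained from $F'$ by adding a hole. Up to a twist in $F'$ and boundary twists, $t_5$ pushes this hole along a non-separating simple loop. The images of this loop under the mapping class group of $F'$ generate $\pi_1F'$. By the Birman exact sequence, $H$ and the boundary twists again generate the mapping class group of $F$.
\end{proof}

If $n\geq1$, Lemma~\ref{induction} gives a point adapted to $S$. It is fixed by $\Gamma$, by Lemma~\ref{adapted}(2).

If $S$ is closed, take a chain $x_1,\dots,x_{2g+1}$. Let $F_1$ be the complement of the handle around $x_{2g}\cup x_{2g+1}$, and let $F_2$ be the complement of the handle around $x_1\cup x_2$. By Lemma~\ref{induction} and (G1), some point $e$ is adapted to both. By (G2), it is fixed by $t_4,\dots,t_{2g-2}$. Applying (G2) to $F_1$ and a neighbourhood of $x_5\cup\dots\cup x_{2g+1}$ shows that it is fixed by $t_1,t_2,t_3$. By symmetry it is fixed by $t_{2g-1},t_{2g},t_{2g+1}$. Lemma~\ref{boundary} supplies the last of Humphries' generators, so $e$ is fixed by $\Gamma$. This proves Proposition~\ref{step}. \qed

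\section{Proof of the main Theorems \ref{main} and \ref{teich}}

We first prove Theorem~\ref{main} when $\cA$ is a field. We claim that
\begin{equation}\label{three}
(\Der\cA)^\Gamma=0,\qquad H^1(\Gamma,\Der\cA)=0,\qquad(\Lambda^2\Der\cA)^\Gamma=Z\,\Pi.
\end{equation}
For $\cA=K$, these are Lemma~\ref{fields}, Proposition~\ref{step} and Lemma~\ref{bivectors}. A framing of a general local system is a diagonalization of the boundary holonomies. So the function field of framed $G$-local systems is $K'=K\otimes_{\C(B)}\C(T^n)$. It inherits \eqref{three}, because $\Gamma$ acts trivially on the finite dimensional factor $\C(T^n)$. Finally, $\C(\cX)$ is the fixed field in $K'$ of the finite group $H^1(S;\operatorname{centre}(G))$, which preserves $\Pi$ and is normalized by $\Gamma$. Averaging over this group shows that the modules in \eqref{three} for $\C(\cX)$ are direct summands of those for $K'$, and the claim follows.

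Let $A$ be a deformation. Suppose that we have $f\in hZ[[h]]$ and an isomorphism of deformations $\theta:\cQ_f/h^m\to A/h^m$, as we trivially do for $m=1$. Lift $\theta$ to a $\C[h]$-linear isomorphism modulo $h^{m+1}$. The two products then differ by $h^m$ times a Hochschild $2$-cocycle. Its class lies in $HH^2(\cA)=\Lambda^2\Der\cA$ \cite{HKR} and does not depend on the lift. It is therefore $\Gamma$-invariant, and belongs to $Z\,\Pi$.

Adding $zh^m$ to $f$, with $z\in Z$, does not affect $\cQ_f/h^m$. It changes the class by $z$ times a fixed non-zero multiple of $\Pi$. So exactly one value of the coefficient of $h^m$ in $f$ makes the class vanish. For this value, the algebra isomorphisms modulo $h^{m+1}$ that lift $\theta$ form an affine space over $\Der\cA$, on which $\Gamma$ acts by conjugation. By \eqref{three} there is exactly one fixed point. Induction on $m$ proves both existence and uniqueness.

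\medskip
To pass to $\cO=\C[X]$, we must control poles.

\begin{lemma}\label{divisor}
Let $D\subset X$ be a prime divisor preserved by a finite index subgroup $\Gamma'$ of $\Gamma$. Then $\Pi$ does not vanish along $D$, and $TX|_D$ has no $\Gamma'$-invariant rational line subbundle.
\end{lemma}

\begin{proof}
Let $\widetilde D\subset R$ be a prime divisor dominating $D$. It is preserved by a non-zero power of each twist. Let $x_1,\dots,x_4$ be a chain. The corresponding map $R\to G^4$ is flat: it is a projection if $n\geq1$, and we can apply (b) if $n=0$.

We claim that $\widetilde D$ dominates the first three factors. Otherwise, let $k\leq3$ be minimal such that the closure $D_k$ of its image in $G^k$ is a proper subset. By flatness, the closure of its image in $G^4$ is $D_k\times G^{4-k}$. This set is preserved by a power $t_{k+1}^m$, which replaces $u_k$ by $u_ku_{k+1}^{-m}$. So $D_k$ is invariant under all right translations of its last factor, contradicting the minimality of $k$.

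A very general point $\rho$ of $\widetilde D$ is therefore very general on every two-holed torus with connected complement. In particular, $X$ is smooth at $\rho$, the bivector $\Pi$ does not vanish there, and Lemma~\ref{span} holds at $\rho$ for $F=S$. Moreover, for every non-separating curve $\alpha$, the map $\xi_\alpha$ is injective and the powers of the holonomy $a$ are dense in a maximal torus $T$.

Let $\mathcal L$ be an invariant line subbundle. The differential of $t_\alpha^j$ at $\rho$ is $1\pm jN_\alpha$ followed by the differential of bending by $a^j$. As $j$ runs over the integers with $t_\alpha^j\in\Gamma'$, the pairs $(a^j,j)$ are Zariski dense in $T\times\C$. Hence $(1+N_\alpha)\mathcal L_\rho$ lies in the closure of the graph of $\mathcal L$, and so equals $\mathcal L_\rho$. Since $N_\alpha$ is nilpotent, it follows that $\ell_\alpha\mathcal L_\rho=0$ for every $\alpha$. This contradicts Lemma~\ref{span}.
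\end{proof}

Let $A$ be a deformation of $\cO$. In $A/h^m$, the elements that are non-zero modulo $h$ form an Ore set of regular elements, because iterated commutators vanish. Inverting them and passing to the limit embeds $A$ in a deformation $A^{\mathrm{loc}}$ of $K$, with $A\cap h^mA^{\mathrm{loc}}=h^mA$. Similarly we get $\cQ^{\mathrm{loc}}$. We identify it $\C(B)[[h]]$-linearly with $K[[h]]$, in a way that extends $\cQ=\cO[[h]]$. It is then a quantization of $K$.

By the case already proved, we can identify $A^{\mathrm{loc}}$ with $(\cQ^{\mathrm{loc}})_f=K[[h]]$ for a unique series $f=\sum f_jh^j$ with $f_j\in\C(B)$. Isomorphisms extend to the localizations, so uniqueness is clear. It remains to show that the $f_j$ are regular and that $A=\cO[[h]]$.

Suppose inductively that $f_1,\dots,f_{m-1}$ are regular and that $A$ agrees with $\cO[[h]]$ modulo $h^m$. Let $\overline A$ be the image of $A$ modulo $h^{m+1}$. It contains $h\cO[h]$, and it meets $h^mK$ in $h^m\cO$. For $p\in\cO$, there is thus a unique $d(p)\in K/\cO$ with $p+h^md(p)\in\overline A$.

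Taking the commutator of two such elements gives $f_m\{p,p'\}\in\cO$. The polar divisors of the invariant function $f_m$ have finite $\Gamma$-orbits, so $\Pi$ does not vanish along them by Lemma~\ref{divisor}. Hence there are no such divisors, and $f_m$ is regular because $X$ is normal.

The product and the action now preserve $\cO[h]$ modulo $h^{m+1}$. It follows that $d:\cO\to K/\cO$ is an equivariant derivation. Since $\cO$ is finitely generated, $d$ has poles along finitely many prime divisors, which $\Gamma$ permutes. The leading polar term along any one of them, $D$, would define a line subbundle of $TX|_D$ invariant under a finite index subgroup. This is excluded by Lemma~\ref{divisor}, so $d=0$ by normality. This completes the induction, and the proof of Theorem~\ref{main}. \qed

\medskip
We finally prove Theorem~\ref{teich}. Take $G=\mathrm{SL}_2$ and $\cA=\C(\cX)$, and fix a triangulation $\lambda_0$. By Conditions (1)--(3), letting $\varphi$ act by $\Psi_{\lambda_0,\varphi\lambda_0}\circ\varphi_*$ makes $\cD_{\lambda_0}$ a deformation $A^\Psi$ of $\cA$. In the same way we get $A^\Phi$.

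The field $Z$ consists of the functions of the boundary eigenvalues, which are the Casimir functions. It is therefore generated by the monomials whose exponent lies in the kernel of $(\sigma_{ij})$. These monomials are central, and the $\Phi_{\lambda\lambda'}$ transform them as in the classical case \cite{BL}. So $\cQ=A^\Phi$ is a quantization, and Theorem~\ref{main} gives a unique isomorphism $\theta:A^\Psi\to\cQ_f$.

We claim that $f=h$. Write $\cA=Z(y_1,\dots,y_{2d})$, where the $y_i$ are monomials. Let $\operatorname{tr}:\cA\to Z$ be the constant term of the iterated Laurent expansion in the $y_i$. It vanishes on the image of each $y_i\partial_{y_i}$, and every Moyal commutator is a sum of such derivatives. So $\operatorname{tr}$ extends to a trace on $\cQ_f$. By the Campbell-Hausdorff formula, $\operatorname{tr}\circ\log$ is a homomorphism $1+h\cQ_f\to Z[[h]]$, and it is invariant under conjugation by all units.

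Write $\theta(Y_i)=Y_i*w_i$ with $w_i\in1+h\cQ_f$, and choose $i,j$ with $\sigma_{ij}\neq0$. The group commutator of $\theta(Y_i)$ and $\theta(Y_j)$ equals $e^{2\sigma_{ij}h}$. It also equals $e^{2\sigma_{ij}f}$ times a product of conjugates of $w_i$, $w_j$, $w_i^{-1}$ and $w_j^{-1}$, one of each. Applying $\operatorname{tr}\circ\log$ gives $f=h$.

Thus $\theta^{-1}$ is an automorphism of $\cD_{\lambda_0}$ that carries the action defined by $\Phi$ to the action defined by $\Psi$. Put
$$\Theta_\lambda=\Psi_{\lambda\lambda_0}\circ\theta^{-1}\circ\Phi_{\lambda_0\lambda}.$$
Then $\Psi_{\lambda\lambda'}=\Theta_\lambda\circ\Phi_{\lambda\lambda'}\circ\Theta_{\lambda'}^{-1}$, and the equivariance of $\theta$ gives $\Theta_{\varphi\lambda}\circ\varphi_*=\varphi_*\circ\Theta_\lambda$. Conversely, any family with these properties is determined by $\Theta_{\lambda_0}$, which is an isomorphism $A^\Phi\to A^\Psi$ and so equals $\theta^{-1}$. This proves Theorem~\ref{teich}. \qed

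\end{document}
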